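\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\fp}{\mathfrak p}

\title[Sign changes of Gauss sums]{Sign changes of Gauss sums of
arbitrary order at rational primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
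D. R. Heath-Brown and S. J. Patterson proved that cubic Gauss sums are
equidistributed at primes, and Patterson extended this to every order
\(n\) over fields containing the \(n\)-th roots of unity. Unless \(n\) is
\(3\), \(4\), or \(6\), his theorem does not cover the classical sums
\(\sum_{x\bmod p}e(x^n/p)\). Assuming the generalized Riemann hypothesis,
we prove for every \(n\ge3\) that these sums take each sign at
\(\gg X(\log X)^{-\frac n2-\eps}\) primes \(p\equiv1\pmod{2n}\) in
\((X,2X]\). More generally, we show that no finite set of Hecke characters
determines the Gauss sums of order \(n\), even approximately. We also
prove that, for an odd prime \(\ell\), the limit points of the normalized
Gauss sums of order \(\ell\) fill a proportion at least
\(1-\frac1\ell\) of the unit circle.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Gauss sums of a fixed order \(n\ge3\) as their
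prime modulus varies. These are the sums
\[
G_n(a;p)=\sum_{x\bmod p}e\left(\frac{ax^n}{p}\right),
\qquad
\tau(\chi)=\sum_{x\bmod p}\chi(x)e\left(\frac xp\right),
\]
where \(e(x)=e^{2\pi ix}\), the nonzero integer \(a\) is fixed,
\(p\equiv1\pmod n\) is a prime not dividing \(a\), and \(\chi\) is a
Dirichlet character modulo \(p\) of exact order \(n\). They are related by
\begin{equation}
G_n(a;p)=\sum_{j=1}^{n-1}\overline\chi(a)^j\tau(\chi^j).
\label{eq:G-tau}
\end{equation}
The sum \(G_n(a;p)\) is real when \(p\equiv1\pmod{2n}\), which is no
restriction if \(n\) is odd. The quantities \(\tau(\chi)^n\) and
\(\tau(\chi^j)\tau(\chi)^{-j}\) can be expressed through Jacobi sums.
They determine \(\tau(\chi)\) only up to an \(n\)-th root of unity, and
they do not tell us the sign of \(G_n(a;p)\). For order \(2\), Gauss
removed the ambiguity, and his answer depends only on \(p\) modulo \(4\).
The problem for higher orders goes back to Kummer. Its history is
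described by B. C. Berndt and R. J. Evans \cite{BE}.

C. R. Matthews \cite{Matthews} expressed the cubic and quartic Gauss sums
as products of values of elliptic functions. D. R. Heath-Brown and
S. J. Patterson \cite{HBP} proved that the normalized cubic Gauss sums are
equidistributed on the unit circle. In particular, \(G_3(1;p)\) has each
sign for half of the primes \(p\equiv1\pmod3\). The lower order bias
predicted by Patterson was established under GRH by A. Dunn and
M. Radziwi\l\l{} \cite{DR}, and an unconditional proof is given in the
recent preprint \cite{OAIcubic}. C. David, A. Dunn, A. Hamieh, and H. Lin
\cite{DDHL} obtained strong bounds for sums of quartic Gauss sums over
primes.

S. J. Patterson \cite{Patterson} proved an equidistribution theorem for
every order \(n\), over number fields containing the \(n\)-th roots of
unity. His Gauss sums are those which occur in metaplectic Eisenstein
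series, and they are formed with an additive character of the number
field. Suppose that \(\pi\in\Z[e(1/n)]\) has prime norm \(p\nmid n\), and
let \(\chi(x)=\left(\frac x\pi\right)_n\). The integer \(\Tr(p/\pi)\) is
congruent to \(p/\pi=\prod_{\sigma\ne1}\sigma\pi\) modulo \(\pi\), where
\(\sigma\) runs over the automorphisms of \(\Q(e(1/n))\). Hence
\begin{equation}
\tau(\chi)=\prod_{\sigma\ne1}\left(\frac{\sigma\pi}{\pi}\right)_n\cdot
\sum_{x\bmod\pi}\left(\frac x\pi\right)_n
e\left(\Tr\frac x\pi\right).
\label{eq:spin}
\end{equation}
Patterson's theorem is about the sum on the right. For \(n=3,4,6\), the
product has a single factor, which is evaluated by the reciprocity law.
For all other \(n\), it involves spins of \(\pi\), in the sense of
J. B. Friedlander, H. Iwaniec, B. Mazur, and K. Rubin \cite{FIMR}. This
product is itself an \(n\)-th root of unity, so Patterson's theorem does
not control the root of unity in \(\tau(\chi)\). As far as we are aware,
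it has not been shown, even under GRH, that \(G_5(1;p)\) is positive for
infinitely many primes, or that it is negative for infinitely many primes.
For the analogous question about Kloosterman sums, \'E. Fouvry and
Ph. Michel \cite{FM} obtained sign changes along almost prime moduli. Our
first result settles the question for Gauss sums of every order, along the
primes, under GRH.

Throughout the paper, \(\TT\) is the unit circle, \(\mu_n\subset\TT\) is
the group of \(n\)-th roots of unity, and \(K=\Q(\mu_n)\). By GRH for a
number field we mean the Riemann hypothesis for the \(L\)-functions of all
its unitary Hecke characters.

\begin{theorem}\label{thm:signs}
Let \(n\ge3\), and assume GRH for \(K\). Fix an integer \(a\ne0\), a sign
\(s\in\{1,-1\}\), and \(\delta,\eps>0\). Then, for all sufficiently large
\(X\),
\begin{equation}
\#\left\{X<p\le2X:\ p\equiv1\ (\mathrm{mod}\ 2n),\
\left|\frac{G_n(a;p)}{\sqrt p}-s\right|<\delta\right\}
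\gg\frac{X}{(\log X)^{\frac n2+\eps}}.
\label{eq:signs}
\end{equation}
In particular, \(G_n(a;p)\) changes sign infinitely often as \(p\) runs
over the primes congruent to \(1\) modulo \(2n\).
\end{theorem}

We deduce this from a general statement, which says that there is no law
like that of Gauss for any order \(n\ge3\). Let \(F\subset\CC\) be a
number field containing \(K\). A prime ideal \(\fp\nmid n\) of \(F\) whose
norm is a rational prime \(p\) defines a Dirichlet character modulo \(p\)
of exact order \(n\), and a normalized Gauss sum, by
\[
\chi_\fp(x)=\left(\frac x\fp\right)_n,\qquad
\gamma(\fp)=-\frac{\tau(\chi_\fp)}{\sqrt p}\in\TT.
\]
The letter \(\fp\) always denotes such a prime ideal, and \(p\) its norm.
We call a unitary Hecke character \emph{normalized} if it is trivial on
the positive real numbers, embedded diagonally at the infinite places.
Given normalized Hecke characters \(\Psi=(\psi_1,\dots,\psi_r)\) of \(F\)
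and \(k\in\Z^r\), write \(\Psi^k=\psi_1^{k_1}\cdots\psi_r^{k_r}\), and put
\begin{equation}
T_\Psi=\left\{x\in\TT^r:\ x^k=1\text{ whenever }\Psi^k
\text{ is trivial}\right\}.
\label{eq:T}
\end{equation}
This is the compact group in which the values \(\Psi(\fp)\) are
equidistributed, by Hecke's theorem.

\begin{theorem}\label{thm:no-law}
Let \(n\ge3\), and assume GRH for \(F\). With \(\Psi\) as above, fix an
open set \(U\subset\TT^r\) which meets \(T_\Psi\), a point \(z\in\CC\),
and \(\eps>0\). Then, for all sufficiently large \(X\),
\begin{equation}
\#\left\{\fp:\ X<p\le2X,\ \Psi(\fp)\in U,\
|\gamma(\fp)-z|>\frac1n\right\}
\gg\frac{X}{(\log X)^{\frac n2+\eps}}.
\label{eq:no-law}
\end{equation}
\end{theorem}

The condition \(\Psi(\fp)\in U\) can prescribe congruences, power residue
symbols, and the arguments of Jacobi sums to any fixed accuracy. It can
also prescribe a Frobenius element \(\sigma\) in a finite Galois extension
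\(E/K\). For this, take \(F\) to be the fixed field of \(\sigma\), and
include a faithful character of \(\Gal(E/F)\) in \(\Psi\). Thus no
combination of such conditions confines \(\gamma(\fp)\) to a disc of
radius \(\frac1n\).

When the order is prime, the Jacobi sums can be prescribed freely, and we
obtain more.

\begin{theorem}\label{thm:limit}
Let \(\ell\) be an odd prime, and assume GRH for \(\Q(\mu_\ell)\). Let
\(Z_\ell\subset\TT\) be the set of limit points of \(\tau(\chi)/\sqrt p\)
as \(p\to\infty\), where \(\chi\) runs over the characters of order
\(\ell\) and prime conductor \(p\).
\begin{enumerate}
\item For every \(z\in\TT\), the set \(Z_\ell\) contains at least
\(\ell-1\) of the \(\ell\) points of \(z\mu_\ell\). Consequently, its
normalized Lebesgue measure is at least \(1-\frac1\ell\).
\item The number \(\sqrt\ell\) is a limit point of
\(|G_\ell(1;p)|/\sqrt p\).
\end{enumerate}
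\end{theorem}

These theorems do not give a positive proportion of the primes, and the
equidistribution of \(\tau(\chi)/\sqrt p\) for \(n\ne3,4,6\) remains open.
Proofs of the Riemann hypothesis for Hecke characters of finite order have
recently been announced; see, for example, \cite{ERH}. Our argument also
involves characters of infinite order, so we keep GRH as a hypothesis.

The proof does not use metaplectic forms. We average the Gauss sum against
a very short character sum \(A(\fp)\), of length \(L\asymp(\log X)^n\).
Poisson summation turns \(\gamma(\fp)A(\fp)\) into a character sum of
length \(X/L\) with no Gauss sum in it. Under GRH, its mean value over
\(\fp\) is therefore \(O(\log X)\), uniformly in \(L\), and the same holds
after twisting by a fixed Hecke character. On the other hand, the perfect
\(n\)-th powers give \(A(\fp)\) a mean value of size \(L^{\frac1n}\). The
two estimates are incompatible if \(\gamma(\fp)\) is locally a smooth
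function of \(\Psi(\fp)\).

The ingredients have precedents. S. Baier and M. P. Young \cite{BY}
average Dirichlet characters of fixed order by regarding
\(\fp\mapsto\chi_\fp(u)\) as a Hecke character. Poisson summation, GRH,
and the contribution of the cubes are combined in the dispersion estimate
of Dunn and Radziwi\l\l{} \cite{DR}, and perfect powers serve as repeated
copies of a single sum in \cite{OAIquasi}. Those arguments apply Poisson
summation to a mean square over \(\Q(\sqrt{-3})\). Here we apply it over
\(\Z\), to one character at a time, and so the spins in \eqref{eq:spin}
never appear.

Section~\ref{sec:preliminaries} collects the facts that we need about
residue symbols, Jacobi sums, and sums over primes. We prove
Theorem~\ref{thm:no-law} in Section~\ref{sec:proof}, and deduce
Theorems~\ref{thm:signs} and~\ref{thm:limit} in
Section~\ref{sec:applications}. Implied constants may depend on all the
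data that are fixed in the theorems.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Residue symbols}

We identify each Hecke character of \(F\) with the associated primitive
character on ideals. The normalized characters form a group, which
contains the characters of finite order. The \(L\)-function of a
nontrivial normalized character is entire.

Since \(n\ge3\), every infinite place \(v\) of \(F\) is complex. If
\(\psi\) has conductor \(\mathfrak f_\psi\) and components
\(x\mapsto(x/|x|)^{k_v}|x|^{it_v}\) at these places, we put
\[
C(\psi)=N\mathfrak f_\psi\prod_{v\mid\infty}(3+|k_v|+|t_v|).
\]
Then \(C(\overline\psi)=C(\psi)\) and
\(C(\psi\psi')\le C(\psi)C(\psi')\).

For a nonzero integer \(u\), let \(\theta_u\) be the Hecke character of
\(F\) given by
\(\theta_u(\mathfrak a)=\left(\frac u{\mathfrak a}\right)_n\) on the
ideals prime to \(nu\). It corresponds by class field theory to a faithful
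character of \(\Gal(F(u^{1/n})/F)\). It is unramified outside \(nu\), it
is at most tamely ramified outside \(n\), and its conductor exponents
above \(n\) are bounded in terms of \(F\) and \(n\). Therefore
\begin{equation}
\log C(\theta_u)\ll\log(2|u|).
\label{eq:theta-conductor}
\end{equation}

\begin{lemma}\label{lem:ramification}
Let \(M\) be a positive integer divisible by \(n\) and by the discriminant
of \(F\). If \(\theta_u\) is unramified outside \(M\), then
\(u=\pm u_0v^n\) with positive integers \(u_0\mid M^{n-1}\) and \(v\). If,
in addition, \(u>0\) and \((u,M)=1\), then \(u\) is an \(n\)-th power.
\end{lemma}

\begin{proof}
Let \(q\nmid M\) be a rational prime. Then \(q\) is unramified in \(F\),
and hence in \(F(u^{1/n})\). Taking the valuation of \(u^{1/n}\) at a
prime above \(q\), we find that \(n\mid\ord_qu\). Both assertions follow.
\end{proof}

\subsection{Gauss sums}

For \(1\le j\le n-1\), put
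\[
\gamma_j(\fp)=-\frac{\tau(\chi_\fp^j)}{\sqrt p},
\]
so that \(\gamma_1=\gamma\). We use the theorem of A. Weil \cite{Weil} on
Jacobi sums in the following form.

\begin{lemma}[Weil]\label{lem:weil}
Take \(F=K\). Let \(m_1,\dots,m_{n-1}\) be integers such that
\(\sum_jjm_j\equiv0\pmod n\). Then
\(\prod_j\tau(\chi_\fp^j)^{m_j}\in K^\times\) for every \(\fp\). Moreover,
there is a normalized Hecke character of \(K\), unramified outside \(n\),
whose value at every \(\fp\) is \(\prod_j\gamma_j(\fp)^{m_j}\).
\end{lemma}

Weil proves that \(\prod_j(-\tau(\chi_\fp^j))^{m_j}\) is the value of an
algebraic Hecke character. Division by its absolute value leaves
components of the form \((x/|x|)^k\) at the infinite places, so the
resulting character is normalized.

In particular, there are normalized Hecke characters
\(J_1,\dots,J_{n-1}\) of \(K\) such that
\begin{equation}
J_1(\fp)=\gamma(\fp)^n,\qquad
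J_j(\fp)=\gamma_j(\fp)\gamma(\fp)^{-j}\quad(2\le j\le n-1).
\label{eq:J}
\end{equation}
For integers \(k_j\), we have
\begin{equation}
\prod_jJ_j(\fp)^{k_j}=\prod_j\gamma_j(\fp)^{m_j},\qquad
m_1=nk_1-\sum_{j\ge2}jk_j,\qquad m_j=k_j\quad(j\ge2).
\label{eq:k-m}
\end{equation}
A prime \(\fp\) of a larger field \(F\) defines the same Dirichlet
character as the prime \(N_{F/K}\fp\) of \(K\). Thus \eqref{eq:J} also
holds over \(F\), with the normalized characters \(J_j\circ N_{F/K}\).

\subsection{Estimating sums over primes}

For a Hecke character \(\eta\), let \(\Delta(\eta)=1\) if \(\eta\) is
trivial, and \(\Delta(\eta)=0\) otherwise. The next lemma is our only use
of GRH.

\begin{lemma}\label{lem:primes}
Assume GRH for \(F\). Let \(\psi\) be a normalized Hecke character of
\(F\), let \(u\) be a nonzero integer, and let \(V\) be a smooth function
supported in \([1,2]\). Then, for \(X\ge2\),
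\begin{align*}
\sum_\fp\psi(\fp)\chi_\fp(u)V\left(\frac pX\right)\log p
={}&\Delta(\psi\theta_u)X\int_1^2V(x)\,dx\\
&+O\left(\|V\|_{C^2}X^{\frac12}\log\bigl(X|u|C(\psi)\bigr)\right).
\end{align*}
The implied constant depends only on \(F\) and \(n\).
\end{lemma}

\begin{proof}
We may suppose that \(\|V\|_{C^2}=1\). Put \(\eta=\psi\theta_u\) and
\(\widetilde V(s)=\int_0^\infty V(x)x^{s-1}\,dx\). Two integrations by
parts give \(\widetilde V(\frac12+it)\ll(1+|t|)^{-2}\). Apply the explicit
formula \cite[Theorem 5.11]{IK} to
\[
\sum_{\mathfrak a}\Lambda(\mathfrak a)\eta(\mathfrak a)
V\left(\frac{N\mathfrak a}X\right).
\]
The pole contributes \(\Delta(\eta)\widetilde V(1)X\), and a nontrivial
zero \(\rho\) contributes \(-\widetilde V(\rho)X^\rho\). There are
\(O(\log(C(\eta)(1+|t|)))\) zeros with \(|\Im\rho-t|\le1\), by
\cite[Proposition 5.7]{IK}. Under GRH, their total contribution is
\(O(X^{\frac12}\log C(\eta))\). By Stirling's formula, the remaining terms
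obey the same bound.

The prime powers \(\mathfrak a\) whose norm is not a rational prime
contribute \(O(X^{\frac12})\), and the primes dividing \(n\) contribute
\(O(1)\). Finally, \(\eta(\fp)=\psi(\fp)\chi_\fp(u)\) unless
\(\fp\mid u\mathfrak f_\psi\), and these exceptional primes contribute
\(O(\log(|u|C(\psi)))\). We conclude by \eqref{eq:theta-conductor}.
\end{proof}

\section{Proof of Theorem~\ref{thm:no-law}}\label{sec:proof}

\subsection{Initial treatment}

By duality, the characters of \(\TT^r\) that are trivial on \(T_\Psi\) are
exactly the monomials \(x^k\) for which \(\Psi^k\) is trivial. If
\(\Psi'\) is obtained by adjoining one more character to \(\Psi\), it
follows that the projection \(T_{\Psi'}\to T_\Psi\) is injective on
character groups, and hence surjective. We may therefore assume that
\(\psi_1=J_1\circ N_{F/K}\). Then
\begin{equation}
\psi_1(\fp)=\gamma(\fp)^n.
\label{eq:psi1}
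\end{equation}

Choose \(t\in U\cap T_\Psi\). Among the \(n\)-th roots of its first
coordinate \(t_1\), let \(z_0\) be one nearest to \(z\). For
\(\zeta\in\mu_n\) with \(\zeta\ne1\), we have
\[
|\zeta z_0-z|\ge\frac12|\zeta z_0-z_0|\ge\sin\frac\pi n\ge\frac2n.
\]
After replacing \(U\) by a smaller neighborhood of \(t\), we can find a
smooth function \(\varphi:U\to\TT\) such that
\[
\varphi(x)^n=x_1,\qquad|\varphi(x)-z_0|<\frac1n\qquad(x\in U).
\]
If \(\Psi(\fp)\in U\), then \(\gamma(\fp)=\zeta\varphi(\Psi(\fp))\) for
some \(\zeta\in\mu_n\), by \eqref{eq:psi1}. When \(\zeta\ne1\), the
preceding inequalities give \(|\gamma(\fp)-z|>\frac1n\). It is therefore
enough to prove the lower bound \eqref{eq:no-law} for the set
\begin{equation}
\mathcal E=\left\{\fp:\ X<p\le2X,\ \Psi(\fp)\in U,\
\gamma(\fp)\ne\varphi(\Psi(\fp))\right\}.
\label{eq:E}
\end{equation}

Fix a positive integer \(M\) divisible by \(n\), by the discriminant of
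\(F\), and by the conductors of \(\psi_1,\dots,\psi_r\). Fix also a
nonnegative, nonzero, smooth function \(W\) supported in \([1,2]\). For a
function \(f\) of \(\fp\), write
\[
\langle f\rangle=\sum_\fp f(\fp)W\left(\frac pX\right)\log p.
\]
We take \(X>M\), so that every \(\fp\) in this sum is prime to \(M\). For
\(L\ge1\), define
\[
S_L(\fp)=\sum_{m\ge1}\overline{\chi_\fp}(m)W\left(\frac mL\right),\qquad
A(\fp)=\sum_{\substack{m\ge1\\(m,M)=1}}
\overline{\chi_\fp}(m)W\left(\frac mL\right).
\]
Every smooth function \(h\) on \(\TT^r\) has a Fourier expansion
\(h(x)=\sum_k\widehat h(k)x^k\) with rapidly decaying coefficients. We
shall use it together with the bound
\begin{equation}
\log C(\Psi^k)\ll1+|k|.
\label{eq:Psi-conductor}
\end{equation}

\subsection{The mean value with the Gauss sum}

The essential feature of the following estimate is that it does not grow
with \(L\).

\begin{proposition}\label{prop:dual}
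Let \(\psi\) be a normalized Hecke character of \(F\), unramified outside
\(M\). Uniformly in \(\psi\) and in \(1\le L\le X^{\frac14}\),
\begin{equation}
\langle\psi\gamma S_L\rangle\ll X\log\bigl(XC(\psi)\bigr).
\label{eq:dual}
\end{equation}
Consequently, for every smooth function \(h\) on \(\TT^r\) and
\(M\le L\le X^{\frac14}\),
\begin{equation}
\langle h(\Psi)\gamma A\rangle\ll_hX\log X.
\label{eq:dual-smooth}
\end{equation}
\end{proposition}

\begin{proof}
Put \(W^*(y)=\int W(x)e(xy)\,dx\). Since \(\chi_\fp\) is primitive,
\[
\tau(\chi_\fp)\overline{\chi_\fp}(m)
=\sum_{b\bmod p}\chi_\fp(b)e\left(\frac{bm}p\right)
\]
for every integer \(m\). Poisson summation gives
\[
\sum_{m\in\Z}W\left(\frac mL\right)e\left(\frac{bm}p\right)
=L\sum_{u\equiv b\ (\mathrm{mod}\ p)}W^*\left(\frac{Lu}p\right).
\]
Combining these identities, we obtain
\begin{equation}
\gamma(\fp)S_L(\fp)
=-\frac L{\sqrt p}\sum_{u\ne0}\chi_\fp(u)W^*\left(\frac{Lu}p\right).
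\label{eq:poisson}
\end{equation}

Set
\[
Y=\frac XL,\qquad
V_u(x)=x^{-\frac12}W(x)W^*\left(\frac u{Yx}\right).
\]
Each \(V_u\) is supported in \([1,2]\). As \(W^*\) is a Schwartz function,
\(\|V_u\|_{C^2}\ll(1+|u|/Y)^{-3}\). By \eqref{eq:poisson},
\[
\langle\psi\gamma S_L\rangle
=-\frac L{\sqrt X}\sum_{u\ne0}\sum_\fp
\psi(\fp)\chi_\fp(u)V_u\left(\frac pX\right)\log p.
\]
We apply Lemma~\ref{lem:primes} for each \(u\). The error terms contribute
\[
\ll L\sum_{u\ne0}\left(1+\frac{|u|}Y\right)^{-3}
\log\bigl(X|u|C(\psi)\bigr)
\ll LY\log\bigl(XC(\psi)\bigr)=X\log\bigl(XC(\psi)\bigr).
\]
A main term occurs only when \(\theta_u=\overline\psi\). In that case
\(\theta_u\) is unramified outside \(M\), and
Lemma~\ref{lem:ramification} gives \(u=\pm u_0v^n\) with
\(u_0\mid M^{n-1}\). The main terms therefore contribute
\begin{equation}
\ll LX^{\frac12}\sum_{v\ge1}\left(1+\frac{v^n}Y\right)^{-3}
\ll LX^{\frac12}Y^{\frac1n}.
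\label{eq:dual-main}
\end{equation}
Since \(n\ge3\) and \(L\le X^{\frac14}\), the last expression is at most
\(L^{\frac23}X^{\frac56}\le X\). This proves \eqref{eq:dual}.

For the second assertion, M\"obius inversion and the Fourier expansion of
\(h\) give
\[
\langle h(\Psi)\gamma A\rangle
=\sum_{d\mid M}\mu(d)\sum_{k\in\Z^r}\widehat h(k)
\left\langle\Psi^k\overline{\theta_d}\,\gamma S_{L/d}\right\rangle.
\]
Each character \(\Psi^k\overline{\theta_d}\) is normalized and unramified
outside \(M\), and \(1\le L/d\le X^{\frac14}\). Hence
\eqref{eq:dual-smooth} follows from \eqref{eq:dual} and
\eqref{eq:Psi-conductor}.
\end{proof}

\begin{remark}
For \(n=2\), the bound \eqref{eq:dual-main} is \(XL^{\frac12}\). This is
exactly the size of the main term in Proposition~\ref{prop:powers} below.
The argument then gives no conclusion, in agreement with Gauss's
evaluation of the quadratic sum.
\end{remark}

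\subsection{The mean value without the Gauss sum}

Fix a nonnegative smooth function \(w\) on \(\TT^r\), with compact support
in \(U\), such that \(w(t)>0\). Let \(\nu\) be the Haar probability
measure on \(T_\Psi\). Since \(t\in T_\Psi\), the constant
\[
c=\int_{T_\Psi}w\,d\nu\cdot\int_0^\infty W(x)\,dx\cdot
\int_0^\infty W(x^n)\,dx
\]
is strictly positive.

\begin{proposition}\label{prop:powers}
Uniformly for \(1\le L\le X^{\frac14}\),
\begin{equation}
\langle w(\Psi)A\rangle=c\,\frac{\phi(M)}M\,XL^{\frac1n}+O(X),
\label{eq:powers}
\end{equation}
where \(\phi\) is Euler's function.
\end{proposition}

\begin{proof}
We have \(\overline{\chi_\fp}(m)=\chi_\fp(m^{n-1})\). Expand \(w\) in its
Fourier series and apply Lemma~\ref{lem:primes} with \(\psi=\Psi^k\) and
\(u=m^{n-1}\). By \eqref{eq:Psi-conductor}, we obtain
\begin{align*}
\langle w(\Psi)A\rangle
={}&X\int_0^\infty W(x)\,dx\sum_{k\in\Z^r}\widehat w(k)
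\sum_{(m,M)=1}W\left(\frac mL\right)
\Delta\left(\Psi^k\overline{\theta_m}\right)\\
&+O\left(LX^{\frac12}\log X\right).
\end{align*}
The error term is \(O(X)\). If \(\theta_m=\Psi^k\), then \(\theta_m\) is
unramified outside \(M\). By Lemma~\ref{lem:ramification}, \(m\) is an
\(n\)-th power, so both \(\theta_m\) and \(\Psi^k\) are trivial.
Conversely, \(\Delta(\Psi^k\overline{\theta_m})=1\) whenever \(m\) is an
\(n\)-th power and \(\Psi^k\) is trivial. The double sum is thus the
product of
\[
\sum_{k\in\Z^r}\widehat w(k)\Delta(\Psi^k)=\int_{T_\Psi}w\,d\nu
\]
and
\[
\sum_{\substack{v\ge1\\(v,M)=1}}W\left(\frac{v^n}L\right)
=\frac{\phi(M)}M\,L^{\frac1n}\int_0^\infty W(x^n)\,dx+O(1).
\]
This proves \eqref{eq:powers}.
\end{proof}

\subsection{Moments of the short character sum}

\begin{lemma}\label{lem:moments}
Fix an integer \(g\ge1\). Uniformly for \(1\le L\le X^{\frac1{4g}}\),
\[
\left\langle|A|^{2g}\right\rangle\ll_gXL^{g+1}.
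\]
\end{lemma}

\begin{proof}
On expanding the power, we obtain \(O(L^{2g})\) terms \(\chi_\fp(u)\) with
bounded coefficients, where
\[
u=(m_1\cdots m_g)^{n-1}m_{g+1}\cdots m_{2g},\qquad
1\le m_i\le2L,\qquad(m_i,M)=1.
\]
Apply Lemma~\ref{lem:primes} with \(\psi\) trivial. The error terms
contribute \(O(L^{2g}X^{\frac12}\log X)\), which is \(O(XL^g)\).

By Lemma~\ref{lem:ramification}, a main term occurs only when \(u\) is an
\(n\)-th power. A prime dividing \(m_1\cdots m_{2g}\) exactly once would
have exponent \(1\) or \(n-1\) in \(u\). Hence this product must be
squarefull. There are \(O(L^g)\) squarefull integers up to \((2L)^{2g}\).
By the divisor bound, each has \(O_g(L)\) factorizations into \(2g\)
factors. Every main term is \(O(X)\), so the lemma follows.
\end{proof}

\subsection{Completion of the proof}

The function \(h=w\overline\varphi\), extended by zero outside \(U\), is
smooth on \(\TT^r\). Put
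\[
D(\fp)=w(\Psi(\fp))-h(\Psi(\fp))\gamma(\fp).
\]
This function is bounded. For \(X<p\le2X\), it vanishes unless
\(\fp\in\mathcal E\), by \eqref{eq:E}. Subtracting \eqref{eq:dual-smooth}
from \eqref{eq:powers}, we find that
\[
\langle DA\rangle=c\,\frac{\phi(M)}M\,XL^{\frac1n}+O(X\log X),
\]
uniformly for \(M\le L\le X^{\frac14}\). We now take \(L=(B\log X)^n\),
where \(B\) is a sufficiently large constant. Then
\[
XL^{\frac1n}\ll|\langle DA\rangle|
\ll\left\langle\mathbf 1_{\mathcal E}|A|\right\rangle.
\]
For fixed \(g\) and large \(X\), H\"older's inequality and
Lemma~\ref{lem:moments} give
\[
\left(XL^{\frac1n}\right)^{2g}
\ll\langle\mathbf 1_{\mathcal E}\rangle^{2g-1}
\left\langle|A|^{2g}\right\rangle
\ll(\#\mathcal E\cdot\log X)^{2g-1}XL^{g+1}.
\]
It follows that
\[
\#\mathcal E\gg_g\frac X{\log X}\,(\log X)^{\frac{2g-n(g+1)}{2g-1}}.
\]
The last exponent tends to \(1-\frac n2\) as \(g\to\infty\). Choosing
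\(g\) large in terms of \(n\) and \(\eps\), we obtain \eqref{eq:no-law}.
This proves Theorem~\ref{thm:no-law}.

\section{Signs and limit points of the Gauss sums}\label{sec:applications}

In this section \(F=K\). Once the Jacobi sums are prescribed, there are
\(n\) candidates for the vector \((\gamma_1,\dots,\gamma_{n-1})\), and
Theorem~\ref{thm:no-law} allows us to discard any one of them. We choose
the Jacobi sums so that all the other candidates have the property we
want.

\subsection{Sign changes}

We first check that the values of the Jacobi sums needed for
Theorem~\ref{thm:signs} are admissible.

\begin{lemma}\label{lem:admissible}
Let \(\Psi=(J_1,\dots,J_{n-1},\theta_{-1},\theta_a)\). For
\(s\in\{1,-1\}\), the point
\[
t^{(s)}=\left(s^n,\ (s^{1-j})_{2\le j\le n-1},\ 1,\ 1\right)
\]
belongs to \(T_\Psi\).
\end{lemma}

\begin{proof}
Suppose that \(\Psi^k\) is trivial, and define \(m_1,\dots,m_{n-1}\) from
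\(k_1,\dots,k_{n-1}\) by \eqref{eq:k-m}. Put \(m=\sum_jm_j\). Then
\[
\bigl(t^{(s)}\bigr)^k=s^{nk_1+\sum_{j=2}^{n-1}(1-j)k_j}=s^m.
\]
By \eqref{eq:T}, it is enough to show that \(m\) is even.

The characters \(\theta_{-1}\) and \(\theta_a\) have order dividing \(n\),
so the same is true of \(\prod_jJ_j^{k_j}\). Fix any \(\fp\). By
Lemma~\ref{lem:weil} and \eqref{eq:k-m}, the number
\(\alpha=\prod_j\tau(\chi_\fp^j)^{m_j}\) lies in \(K^\times\) and
satisfies \(\alpha^{2n}=p^{nm}\). Since \(p\) is unramified in \(K\), we
obtain \(m=2\ord_\fp\alpha\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Let \(\eta>0\) be small in terms of \(n\) and \(\delta\). Apply
Theorem~\ref{thm:no-law} with \(\Psi\) as in Lemma~\ref{lem:admissible},
with \(U\) the \(\eta\)-neighborhood of \(t^{(s)}\), and with \(z=s\). Let
\(\fp\) be a prime counted in \eqref{eq:no-law}, where \(X>|a|\).

The last two coordinates of \(\Psi(\fp)\) lie in \(\mu_n\), so
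\(\chi_\fp(-1)=\chi_\fp(a)=1\). The first of these equalities says that
\(\frac{p-1}n\) is even. Since \(\gamma(\fp)^n=s^n+O(\eta)\), there is
\(\zeta\in\mu_n\) such that \(\gamma(\fp)=s\zeta+O(\eta)\). The inequality
\(|\gamma(\fp)-s|>\frac1n\) forces \(\zeta\ne1\). By \eqref{eq:J},
\[
\gamma_j(\fp)=s^{1-j}(s\zeta)^j+O(\eta)=s\zeta^j+O(\eta)
\qquad(1\le j\le n-1).
\]
All these implied constants depend only on \(n\). Substitution in
\eqref{eq:G-tau} gives
\[
\frac{G_n(a;p)}{\sqrt p}=-\sum_{j=1}^{n-1}\gamma_j(\fp)
=-s\sum_{j=1}^{n-1}\zeta^j+O(\eta)=s+O(\eta).
\]
Thus \(p\) is counted in \eqref{eq:signs}. Each rational prime lies below
at most \([K:\Q]\) primes \(\fp\), so the theorem follows.
\end{proof}

\subsection{Limit points for prime order}

Now let \(n=\ell\) be an odd prime, and put \(r=\frac{\ell-1}2\). The
following independence property of Jacobi sums is classical. We include
the short proof.

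\begin{lemma}\label{lem:full-torus}
If \(\Psi=(J_1,\dots,J_r)\), then \(T_\Psi=\TT^r\).
\end{lemma}

\begin{proof}
Suppose that \(\Psi^k\) is trivial, and define \(m_1,\dots,m_r\) by
\eqref{eq:k-m}. The map \(k\mapsto m\) is injective, so it suffices to
show that every \(m_j\) is zero. For a fixed \(\fp\), we have
\[
\prod_{j=1}^r\tau(\chi_\fp^j)^{2\ell m_j}=p^{\ell\sum_jm_j}.
\]
By Stickelberger's relation \cite[Chapter 14, Theorem 2]{IR}, the primes
of \(K\) above \(p\) can be labeled \(\fp_b\), with
\(b\in(\Z/\ell\Z)^\times\), in such a way that
\[
\ord_{\fp_b}\left(\tau(\chi_\fp^j)^\ell\right)
=\ell\left\{\frac{jb}\ell\right\}\qquad(1\le j\le\ell-1).
\]
Here the braces denote the fractional part. Hence
\[
\sum_{j=1}^rm_j\left(\left\{\frac{jb}\ell\right\}-\frac12\right)=0
\]
for every \(b\). Let \(\xi\) be an odd character modulo \(\ell\).
Multiplying by \(\overline\xi(b)\) and summing over \(b\), we get
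\[
L(0,\overline\xi)\sum_{j=1}^rm_j\xi(j)=0.
\]
The first factor is nonzero, by the functional equation and the
nonvanishing of \(L(1,\xi)\). Extend \(j\mapsto m_j\) to an odd function
on \((\Z/\ell\Z)^\times\). This function is orthogonal to every odd
character, so it vanishes.
\end{proof}

\begin{proposition}\label{prop:vectors}
Assume GRH for \(K\). For every \((z_1,\dots,z_r)\in\TT^r\), there are
\(\zeta\in\mu_\ell\) with \(\zeta\ne1\), and a sequence of primes \(\fp\)
with \(p\to\infty\), along which
\[
\frac{\tau(\chi_\fp^j)}{\sqrt p}\longrightarrow z_j\zeta^j
\qquad(1\le j\le r).
\]
\end{proposition}

\begin{proof}
Let \(\Psi=(J_1,\dots,J_r)\), and define \(t\in\TT^r\) by
\[
t_1=(-z_1)^\ell,\qquad t_j=-z_j(-z_1)^{-j}\quad(2\le j\le r).
\]
By Lemma~\ref{lem:full-torus}, we may apply Theorem~\ref{thm:no-law} with
\(z=-z_1\) to a shrinking sequence of neighborhoods of \(t\). We obtain
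primes with \(p\to\infty\), \(\Psi(\fp)\to t\), and
\(|\gamma(\fp)+z_1|>\frac1\ell\). Along a subsequence, \(\gamma(\fp)\)
converges to an \(\ell\)-th root of \(t_1\) other than \(-z_1\). Write
this root as \(-z_1\zeta\). Then \eqref{eq:J} gives
\(\gamma_j(\fp)\to-z_j\zeta^j\) for \(1\le j\le r\), as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Since \(\ell\) is odd, any two distinct points of \(z\mu_\ell\) can be
written as \(y\rho\) and \(y\rho^{-1}\), with \(y\in\TT\) and
\(1\ne\rho\in\mu_\ell\). Apply Proposition~\ref{prop:vectors} with
\(z_1=\dots=z_r=y\). The resulting \(\zeta\) generates \(\mu_\ell\), so
\(\zeta^j\in\{\rho,\rho^{-1}\}\) for some \(1\le j\le r\). The characters
\(\chi_\fp^j\) have order \(\ell\), and therefore one of our two points
belongs to \(Z_\ell\). Thus \(Z_\ell\) omits at most one point of
\(z\mu_\ell\). Equivalently, the \(\ell\) rotations of the open set
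\(\TT\setminus Z_\ell\) by \(\mu_\ell\) are pairwise disjoint. This set
then has measure at most \(\frac1\ell\), which proves the first assertion.

For the second, put \(\kappa=1\) if \(\ell\equiv1\pmod4\), and
\(\kappa=i\) if \(\ell\equiv3\pmod4\). Let
\(z_j=\kappa\left(\frac j\ell\right)\) for \(1\le j\le\ell-1\), where the
symbol is that of Legendre. Then \(z_{\ell-j}=\overline{z_j}\). Characters
of odd order are even, so we also have
\(\tau(\chi_\fp^{\ell-j})=\overline{\tau(\chi_\fp^j)}\). The limits in
Proposition~\ref{prop:vectors} therefore hold for all
\(1\le j\le\ell-1\). By \eqref{eq:G-tau},
\[
\frac{G_\ell(1;p)}{\sqrt p}\longrightarrow
\kappa\sum_{j=1}^{\ell-1}\left(\frac j\ell\right)\zeta^j.
\]
Since \(\zeta\ne1\), the last sum is a quadratic Gauss sum modulo
\(\ell\), of absolute value \(\sqrt\ell\).
\end{proof}

\end{document}
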